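\documentclass[11pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\GK}{GKdim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
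\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A Brunn--Minkowski theorem for simple modules]{A Brunn--Minkowski theorem\\ for the weights of simple modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weights of a simple highest weight module are the lattice points of a convex polyhedron, whose faces and weak faces have been classified. We study how the multiplicities vary over this polyhedron. For finite-dimensional modules they are asymptotically log-concave, by theorems of Okounkov and others which rest on the irreducibility of an algebraic variety. The variety attached to an infinite-dimensional simple module may be reducible.

We prove that asymptotic log-concavity nevertheless holds for every simple module over every finite-dimensional complex Lie algebra, relative to any connected reductive group of symmetries. This gives Brunn--Minkowski inequalities for the weight multiplicities of all simple highest weight modules over all semisimple Lie algebras, and for the $K$-multiplicities of all irreducible admissible representations of connected real reductive groups. It also shows that the asymptotic $K$-support of such a representation is convex. The main tool is a Hodge index theorem for modules over noncommutative graded algebras. The proofs are uniform across types and use no character formula.
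\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All algebras and varieties in this paper are over $\C$. We write $\fa$ for an arbitrary finite-dimensional Lie algebra and $\fg$ for a semisimple one. The latter comes with a Cartan subalgebra $\fh$, roots $\Delta\supset\Delta^+$, simple roots $\alpha_i$, Weyl group $W$ and Weyl vector $\rho$. For $\lambda\in\fh^*$, let $L(\lambda)$ be the simple module of highest weight $\lambda$, and put $J_\lambda=\{i\mid\langle\lambda,\alpha_i^\vee\rangle\in\Z_{\ge0}\}$. For $J\subseteq J_\lambda$, let $\Delta_J^+$ and $W_J$ be the positive roots and the Weyl group of the corresponding Levi subalgebra. Let $L_J(\lambda)$ be its finite-dimensional simple module of highest weight $\lambda$, and $M(\lambda,J)$ the parabolic Verma module. The set of weights of a module $V$ is $\wt V$.

The set $\wt L(\lambda)$ is known, and it is governed by convexity.

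\begin{theorem}[Khare \cite{Kh}, Dhillon--Khare \cite{DK}]\label{Twt}
Let $\lambda\in\fh^*$ and $J=J_\lambda$. Then
\[
\wt L(\lambda)=\wt M(\lambda,J)=\wt L_J(\lambda)-\Z_{\ge0}(\Delta^+\setminus\Delta_J^+).
\]
\end{theorem}

Chari and Greenstein \cite{CG} were led by Kirillov--Reshetikhin modules to certain discrete analogues of faces. Teja showed that the weakest of these notions already detects the faces of the convex hull of the weights.

\begin{theorem}[Teja \cite{Te}]\label{TTeja}
Let $V$ be a highest weight module over a Kac--Moody algebra and $\emptyset\ne Y\subseteq\wt V$. Suppose that $y_1+y_2=x_1+x_2$, with $y_i\in Y$ and $x_i\in\wt V$, always forces $x_1,x_2\in Y$. Then $Y$ is the set of weights on an exposed face of $\conv_\R\wt V$.
\end{theorem}

These theorems record only whether a weight space is zero. It is natural to ask whether the dimensions of the weight spaces also have a convexity property, for instance whether the multiplicity at the midpoint of $x_1$ and $x_2$ is bounded below by a mean of the multiplicities at $x_1$ and $x_2$. For finite-dimensional modules this is true asymptotically.

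\begin{theorem}[Okounkov \cite{Ok}; for tori see also \cite{BP,Gra}]\label{TOk}
Let a connected reductive group act linearly on an irreducible projective variety. As $k\to\infty$, the highest weights in degree $k$ of the homogeneous coordinate ring, divided by $k$ and counted with multiplicity, are distributed according to a log-concave measure. In particular, for $\gamma$ dominant integral, the weight multiplicities of $L(k\gamma)$ are asymptotically log-concave on $\conv_\R(W\gamma)$.
\end{theorem}

In type $A$ there are also inequalities that need no passage to a limit. Huh, Matherne, M\'esz\'aros and St.~Dizier \cite{HMMS} proved log-concavity along roots for finite-dimensional simple modules and for Verma modules, and conjectured it for all $L(\lambda)$ with $\lambda$ integral. Khare, Matherne and St.~Dizier \cite{KMS} proved it for parabolic Verma modules. These exact inequalities already fail for $\mathfrak{sp}_4$ \cite{HMMS}, so we look for an asymptotic statement in general.

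An infinite-dimensional module $V$ has an associated variety, and Theorem \ref{TOk} can be applied to each of its components. The asymptotic multiplicities of $V$ are therefore a \emph{sum} of log-concave functions. Such a sum need not be log-concave, and its support need not be convex. Reducible associated varieties do occur for simple modules. They occur for $L(\lambda)$ in types $B_3$ and $C_3$ \cite{Ta} and in type $A_{11}$ \cite{Wi}, and they are common for real groups. Accordingly, the asymptotic $K$-support of Kashiwara and Vergne \cite{KV} has been known to be a finite union of convex cones; see \cite{Ko}. This leaves two problems.
\begin{itemize}
\item[a)] Are the weight multiplicities of every $L(\lambda)$, in every type, asymptotically log-concave?
\item[b)] Does the same hold for arbitrary simple modules, with the torus replaced by any connected reductive group? In particular, is the asymptotic support convex?
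\end{itemize}
We answer both in the affirmative. The results are as follows.
\begin{itemize}
\item[(1)] Theorem \ref{TOk} extends to every simple module over every finite-dimensional Lie algebra (Theorem \ref{thmA}).
\item[(2)] If the multiplicities are finite, then the asymptotic support is a convex polyhedral cone, on which the multiplicities satisfy a Brunn--Minkowski inequality (Theorem \ref{thmB}).
\item[(3)] For the modules $L(\lambda+k\gamma)$, such an inequality holds on the whole weight polyhedron (Theorem \ref{thmC}).
\item[(4)] All of this follows from a Hodge index theorem for graded modules, in which irreducibility of a variety is replaced by a condition on submodules (Theorem \ref{THodge}).
\end{itemize}
To our knowledge, (1)--(3) were previously available only when the associated cycle is irreducible or the character is explicit, and (4) only for commutative algebras.

The idea behind (4) is to vary the filtration. A filtration of a module degenerates it to a coherent sheaf. If the module is simple, we choose the filtration so that this sheaf is semistable. We then apply Bogomolov's inequality to all twists of the module, choosing a new filtration for each twist.

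Several ingredients are borrowed. The procedure that improves a filtration is Langton's \cite{Lan}, as presented in \cite[\S2.B]{HL}. It was applied to filtrations of flat bundles by Simpson \cite{Si10} and Langer \cite{Lr}. The bound on the gaps between slopes in Proposition \ref{PBog} is the usual one for Higgs sheaves; compare \cite{Si94}. Deducing a Hodge index theorem from a bound on twists goes back to Mattuck--Tate and Grothendieck \cite{Gro}. In Section \ref{SA} we use algebraic forms of the shifting trick and of the Borel construction.

\subsection{Organization of the paper}
Section \ref{Smain} contains the statements. Section \ref{Sprel} lists the known results that we use and proves two elementary lemmas. The Hodge index theorem is proved in Section \ref{SHodge}. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections \ref{SA}, \ref{SB} and \ref{SC}, each from the one before.

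\section{Main results}\label{Smain}

\subsection{Module and weight notation}
Let $U=U(\fa)$, with its Poincar\'e--Birkhoff--Witt filtration $U_0\subseteq U_1\subseteq\cdots$. Let $V\ne0$ be a $U$-module generated by a finite-dimensional subspace $V_0$, and put $V_k=U_kV_0$. Then $\dim V_k$ is a polynomial in $k$ for large $k$. Its degree is the Gelfand--Kirillov dimension $\GK V$. The support of the $S(\fa)$-module $\gr V$ is the \emph{associated variety} of $V$.

\begin{definition}
A nonzero finitely generated $U$-module $V$ is \emph{critical} if $\GK(V/Y)<\GK V$ for every nonzero submodule $Y$. Here $\GK 0=-\infty$.
\end{definition}

Every simple module is critical. If $\fa$ is abelian, so is the coordinate ring of an irreducible closed subvariety of $\fa^*$.

Let $K$ be a connected reductive group acting algebraically on $\fa$ by automorphisms. Fix a maximal torus $T\subseteq K$ and positive roots $\Delta_K^+$. Let $L_K(\nu)$ be the simple $K$-module of highest weight $\nu$. We call $V$ \emph{equivariant} if it has a locally finite algebraic action of $K$ with $g(xv)=(gx)(gv)$ for $g\in K$, $x\in\fa$, $v\in V$. In that case we take $V_0$ to be $K$-stable. For a $K$-module $X$ and $k>0$, put
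\begin{equation}\label{Etheta}
\vartheta(X,k)=\sum_\nu\,[X:L_K(\nu)]\,\dim L_K(\nu)\;\delta_{\nu/k},
\qquad
\tau(X,k)=\frac{\vartheta(X,k)}{\dim X}.
\end{equation}
Here $\delta_x$ is the unit mass at $x$, and $\tau$ is defined when $0<\dim X<\infty$. These are measures on the real span of the characters of $T$, on which we fix a Euclidean norm invariant under the Weyl group of $K$.

For a subset $C$ of the dominant chamber, let $\Phi(C)$ consist of the roots $\alpha\in\Delta_K^+$ whose coroots do not vanish identically on $C$. Put
\[
\varpi_C(x)=\prod_{\alpha\in\Phi(C)}\langle x,\alpha^\vee\rangle .
\]
Up to a constant, this is the leading term of Weyl's dimension formula along $C$. Dividing by it thus passes from dimensions of isotypic components to multiplicities. If $K$ is a torus, then $\varpi_C=1$ and \eqref{Etheta} records the weight multiplicities. A density on a convex set always refers to Lebesgue measure $dx$ on its affine hull.

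\subsection{Multiplicities in arbitrary simple modules}
Our first main result requires no finiteness of the multiplicities.

\begin{thmx}\label{thmA}
Let $V$ be an equivariant $U(\fa)$-module which is simple, or more generally critical, as a $U(\fa)$-module. Then $\tau(V_k,k)$ converges weakly to a probability measure $\tau$. The support of $\tau$ is a convex rational polytope $\Pi$, and
\[
\tau=\varpi_\Pi(x)\,m(x)\,dx
\]
for a positive log-concave function $m$ on the relative interior of $\Pi$.
\end{thmx}

When the multiplicities are finite, the filtration can be forgotten. The \emph{asymptotic support} $\As(V)$ is the set of limits $\lim_j\varepsilon_j\nu_j$, where $\varepsilon_j>0$ tends to $0$ and each $L_K(\nu_j)$ occurs in $V$.

\begin{thmx}\label{thmB}
Let $V$ be as in Theorem \ref{thmA}, with $d=\GK V$, and suppose that $[V:L_K(\nu)]<\infty$ for all $\nu$.
\begin{itemize}
\item[(a)] $C=\As(V)$ is a convex rational polyhedral cone.
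\item[(b)] The measures $k^{-d}\vartheta(V,k)$ converge vaguely to $\varpi_C(x)\,m(x)\,dx$ on $C$. The function $m$ is positive on the relative interior of $C$, and homogeneous of degree $p=d-\dim C-|\Phi(C)|\ge0$.
\item[(c)] If $p=0$, then $m$ is constant. If $p>0$, then on the relative interior of $C$,
\[
m(x+y)^{1/p}\ \ge\ m(x)^{1/p}+m(y)^{1/p}.
\]
\end{itemize}
\end{thmx}

\begin{rem}
Theorem \ref{thmB} applies to the following two classes of modules.
\begin{itemize}
\item[(1)] Harish-Chandra modules of irreducible admissible representations of a connected real reductive group. Here $K$ is the complexification of a maximal compact subgroup. Since $K$ is connected, these modules are simple over the enveloping algebra.
\item[(2)] Simple weight modules over $\fg$ with finite-dimensional weight spaces. After all weights are shifted by a fixed one, they are equivariant for the adjoint torus.
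\end{itemize}
\end{rem}

The key to both theorems is a statement about graded algebras.

\begin{definition}\label{Dstd}
Let $B=\bigoplus_{n\in\Z_{\ge0}^s}B_n$ be a graded associative algebra with $B_0=\C$. We call $B$ \emph{standard} if it has an exhaustive algebra filtration $0=G_{-1}B\subset G_0B\subseteq G_1B\subseteq\cdots$ by graded subspaces, such that $\gr B$ is commutative and is generated by finitely many elements whose degrees are unit vectors of $\Z^s$.

A finitely generated graded $B$-module $M$ has a Hilbert polynomial $h_M$, with $h_M(n)=\dim M_n$ when all coordinates of $n$ are large. Let $\vol_M$ be its homogeneous part of top degree. We call $M$ \emph{critical} if $h_M\neq0$ and $\deg h_{M/N}<\deg h_M$ for every nonzero graded submodule $N$.
\end{definition}

\begin{theorem}[Hodge index theorem]\label{THodge}
Let $M$ be a critical graded module over a standard algebra, and let $d=\deg h_M\ge1$. Then $\vol_M^{1/d}$ is concave on $\R_{>0}^s$.
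\end{theorem}

If $M=B$ is a commutative domain, this is the Brunn--Minkowski inequality of Khovanskii and Teissier for an irreducible subvariety of a product of projective spaces \cite[\S1.6]{Laz}.

\subsection{Multiplicities in simple highest weight modules}
Fix any $\lambda\in\fh^*$. We call an integral weight $\gamma$ \emph{adapted} to $\lambda$ if, for every root $\alpha$ with $\langle\lambda,\alpha^\vee\rangle\in\Z$, the number $\langle\gamma,\alpha^\vee\rangle$ is either zero or of the same strict sign as $\langle\lambda+\rho,\alpha^\vee\rangle$. For example, $\gamma=0$ is always adapted, and $\gamma=\lambda+\rho$ is adapted if $\lambda$ is integral. With $J=J_\lambda$, put
\[
\cP=\conv_\R(W_J\gamma)-\R_{\ge0}(\Delta^+\setminus\Delta_J^+)=\conv_\R\wt M(\gamma,J).
\]
This is one of the polyhedra whose weak faces are classified in \cite{Te}.

\begin{thmx}\label{thmC}
Let $\fg$ be semisimple, $\lambda\in\fh^*$, and $\gamma$ adapted to $\lambda$. There is an integer $p\ge0$ such that, as $k\to\infty$,
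\[
\frac{1}{k^{\,p+\dim\cP}}\sum_{\mu}\dim L(\lambda+k\gamma)_{\lambda+\mu}\;\delta_{\mu/k}\ \longrightarrow\ m(x)\,dx
\]
vaguely, where $m$ is supported on $\cP$ and is positive on its relative interior. If $p=0$, then $m$ is constant there. If $p>0$, then $m^{1/p}$ is concave there.
\end{thmx}

For $\gamma=0$ this describes the single module $L(\lambda)$. For $\lambda=0$ it is the finite-dimensional case of Theorem \ref{TOk}.

\begin{rem}\hfill
\begin{itemize}
\item[(1)] Simplicity cannot just be dropped. Over $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, consider the quotient of the Verma module of highest weight $0$ by the submodule generated by $f_1f_2v_0$. Its weights are $-\Z_{\ge0}\alpha_1\cup-\Z_{\ge0}\alpha_2$, so its asymptotic support is not convex.
\item[(2)] Over a Kac--Moody algebra, the weight spaces of $L(\lambda)$ on a standard face form a simple module over a Levi subalgebra. Theorem \ref{thmC} therefore applies to the standard faces of finite type. We make no claim about the other faces.
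\item[(3)] Our inequalities are asymptotic. They do not imply the exact inequalities conjectured in \cite{HMMS}.
\end{itemize}
\end{rem}

\section{Preliminaries}\label{Sprel}

For a $K$-module $X$, let $X^+$ be the span of its highest weight vectors. A \emph{good filtration} of a graded module $M$ over a standard algebra $B$ is an increasing filtration $(G_jM)_{j\in\Z}$ by graded subspaces with three properties: it is compatible with the filtration of $B$; on each $M_n$ it runs from $0$ to $M_n$ in finitely many steps; and $\gr M$ is finitely generated over $\gr B$. We use the following known facts.

\begin{itemize}
\item[(R1)] \emph{Log-concave measures} \cite{Bo}. Call a Radon measure log-concave if it is zero, or has convex support and a log-concave density on the affine hull of its support. This property is preserved by affine maps, by restriction to convex sets, by multiplication by log-concave functions, and by vague limits on an open convex set.

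\item[(R2)] \emph{Hilbert polynomials.} A graded module over a standard algebra is finitely generated if and only if it has a good filtration. The following facts thereby reduce to the commutative case. Graded submodules of a finitely generated graded module $M$ are finitely generated. The polynomial $\vol_M$ has nonnegative coefficients \cite[\S4]{HHRT}. For $H\in\Z_{>0}^s$ and $D\in\Z^s$, the algebra $B^H=\bigoplus_{j\ge0}B_{jH}$ is standard with $s=1$, and $M^{H,D}=\bigoplus_{j\ge0}M_{D+jH}$ is finitely generated over it.

\item[(R3)] \emph{Sheaves on $\mathbb{P}^d$} \cite[\S1.6 and Theorem 7.3.1]{HL}. We regard Chern classes as numbers. A torsion-free sheaf has a Harder--Narasimhan filtration for the slope $c_1/\rk$. If $d\ge2$, a slope-semistable torsion-free sheaf satisfies Bogomolov's inequality $2\rk\cdot\ch_2\le c_1^2$.

\item[(R4)] \emph{Finite generation} \cite[Theorems 9.4 and 16.8]{Gs}. If $K$ acts on a finitely generated commutative algebra $S$, and compatibly on a finitely generated $S$-module $E$, then $S^+$ is a finitely generated algebra and $E^+$ is a finitely generated $S^+$-module.

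\item[(R5)] \emph{Tensor products} \cite{PRV}. Suppose that the Weyl vector $\rho_K$ is a character of $T$. Let $e_i$ be the simple raising operators of $K$, and for a $K$-module $X$ put
\[
X^{[n]}=\{v\in X\mid e_i^{\,n+1}v=0\text{ for all }i\}.
\]
Taking the coefficient of the highest weight vector of $L_K(n\rho_K)$ is an isomorphism $(X\otimes L_K(n\rho_K))^+\to X^{[n]}$, which lowers weights by $n\rho_K$. These maps are compatible with the Cartan product on $\bigoplus_nL_K(n\rho_K)$.
\end{itemize}

The first lemma allows us to adjoin commuting variables.

\begin{lemma}\label{Lpoly}
If $V$ is a critical $U(\fa)$-module, then $V[y]$ is a critical module over $U(\fa)[y]=U(\fa\oplus\C y)$.
\end{lemma}

\begin{proof}
Let $d=\GK V$, so that $\GK V[y]=d+1$. Let $Y\subseteq V[y]$ be a nonzero submodule. The leading coefficients of its elements, together with $0$, form a nonzero submodule $Y_\infty\subseteq V$. Choose finitely many $v_i\in Y_\infty$ whose symbols generate $\gr Y_\infty\subseteq\gr V$. Choose elements $w_i=v_iy^e+(\text{lower powers of }y)$ of $Y$, with a common exponent $e$.

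Filter $V[y]$ by giving $y$ a degree so large that the symbol of each $w_i$ is the symbol of $v_i$ times $y^e$. Then $\gr(V[y]/Y)$ is a quotient of $(\gr V)[y]\big/y^e(\gr Y_\infty)[y]$. This has dimension at most $\max\{d,\ \GK(V/Y_\infty)+1\}=d$.
\end{proof}

The second lemma gives the existence of the limit measures, and does not use criticality.

\begin{lemma}\label{Llimit}
Let $V\neq0$ be a finitely generated equivariant $U$-module.
\begin{itemize}
\item[(a)] The measures $\tau(V_k,k)$ converge weakly to a probability measure, whose support is a finite union of rational polytopes containing $0$.
\item[(b)] If all multiplicities in $V$ are finite, there is a constant $c_0$ such that $V_k$ contains the $\nu$-isotypic component of $V$ whenever $k\ge c_0(1+\|\nu\|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $E=\gr V$, so that $V_k\cong\bigoplus_{j\le k}E_j$ as $K$-modules. By (R4), $S(\fa)^+$ has finitely many homogeneous generators $f_i$, of degrees $d_i\ge1$ and dominant weights $\nu_i$, and $E^+$ is finitely generated over them. The standard monomials for a Gr\"obner basis of a presentation of $E^+$ split into finitely many translated coordinate orthants. So $E^+$ has a basis which is a finite disjoint union of families
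\[
\Big\{\textstyle\prod_{i\in I}f_i^{a_i}\,v\ \Big|\ a\in\Z_{\ge0}^I\Big\},
\]
where $I$ is a set of indices and $v$ is a homogeneous weight vector.

For one family, $q(a)=\dim L_K(\wt v+\sum a_i\nu_i)$ is a nonzero polynomial with nonnegative coefficients, by Weyl's formula. Divide the contribution of this family to $\vartheta(V_k,k)$ by $k^{|I|+\deg q}$. The result is a Riemann sum. It converges to the image, under $a\mapsto\sum a_i\nu_i$, of the measure on the simplex $\{a\ge0,\ \sum d_ia_i\le1\}$ whose density is the top part of $q$. Summing over the families with the largest exponent $|I|+\deg q$ proves (a).

If the multiplicities are finite, then in each family $\sum a_i\nu_i\ne0$ for every nonzero rational $a\ge0$, and hence for every nonzero real $a\ge0$. So $\sum d_ia_i$ is bounded by a constant times $\|\sum a_i\nu_i\|$. This proves (b).
\end{proof}

\section{A Hodge index theorem for critical modules}\label{SHodge}

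\subsection{Semistable filtrations}
In this subsection and the next, $B$ is standard with $s=1$, and $M$ is a critical graded $B$-module with $d=\deg h_M\ge1$. Put $S=\gr B$. Fix a good filtration of $M$ and put $E=\gr M$. By Noether normalization there are $x_0,\dots,x_d\in S_1$ such that $E$ is finite over the polynomial ring $O=\C[x_0,\dots,x_d]$.

For a finite graded $O$-module $F$, write
\begin{equation}\label{Ecoef}
h_F(n)=\sum_{i=0}^da_i(F)\,\frac{n^{d-i}}{(d-i)!}.
\end{equation}
The associated sheaf on $\mathbb{P}^d$ has rank $\rk F=a_0(F)$ and first Chern class $c_1(F)=a_1(F)-\frac{d+1}2a_0(F)$. These are additive integers that depend only on $h_F$. If $F$ is a torsion module, then $c_1(F)\ge0$, with equality exactly when the support of $F$ in $\operatorname{Spec}O$ has codimension at least $2$. If $\rk F>0$, put $\mu(F)=c_1(F)/\rk F$.

The words torsion and torsion-free will refer to $O$. We call a graded $S$-module $F$ that is finite over $O$ \emph{semistable} if it is torsion-free and $\mu(F')\le\mu(F)$ for all nonzero graded $S$-submodules $F'$.

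The module $E$ has a second grading, by the filtration degree $j$. Let $Y\subseteq E$ be an $S$-submodule that is homogeneous for both gradings. The \emph{modification} of the filtration along $Y$ is
\[
G'_jM=\{v\in G_jM\mid\text{the class of }v\text{ in }G_jM/G_{j-1}M\text{ lies in }Y\}.
\]
It is compatible with the filtration of $B$, and $G_{j-1}M\subseteq G_j'M\subseteq G_jM$. Its associated graded module $E'$ fits into an exact sequence of graded $S$-modules
\begin{equation}\label{Emod}
0\longrightarrow E/Y\longrightarrow E'\longrightarrow Y\longrightarrow0,
\end{equation}
in which the surjection also preserves $j$. So $G'$ is a good filtration, and $E'$ is finite over $O$ with the same support as $E$.

\begin{prop}\label{PLangton}
After finitely many modifications, $\gr M$ is semistable.
\end{prop}

\begin{proof}
We write $G^n$ for the filtration after $n$ modifications and $E^n$ for its associated graded module. The submodule used in the next modification is $Y^n\subseteq E^n$, and $Q^n=E^n/Y^n$.

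\smallskip\noindent\textbf{Step 1:} There is no infinite sequence of modifications such that, for all large $n$,
\begin{itemize}
\item[(i)] $Y^n\ne0$, $\rk Y^n<\rk E$, and $Q^n$ is torsion-free;
\item[(ii)] the map $E^{n+1}\to Y^n$ of \eqref{Emod} embeds $Y^{n+1}$ in $Y^n$, with cokernel supported in codimension at least $2$.
\end{itemize}
Suppose there is one. By \eqref{Emod} and (ii), $Q^n$ embeds in $Q^{n+1}$ with cokernel $Y^n/Y^{n+1}$. So for large $n$ the torsion-free modules $Q^n$ form an increasing chain inside one double dual, which is a finite $O$-module. The chain stabilizes. Hence for large $n$ the maps $Y^{n+1}\to Y^n$ are isomorphisms preserving both gradings. Call this common module $Y$.

Put $N_j=\bigcap_nG_j^nM$ and $N=\bigcup_jN_j$. Since $G_iB\cdot N_j\subseteq N_{i+j}$, the subspace $N$ is a graded submodule of $M$. Each graded piece of $M$ is finite-dimensional. So in each piece, and for fixed $j$, the decreasing sequence $G_j^nM$ is eventually constant. Also $G_j^{n+1}M/G_{j-1}^nM$ is the part of $Y^n$ of filtration degree $j$. It follows that $N_j/N_{j-1}$ has the same Hilbert function as the part of $Y$ of filtration degree $j$. Summing over $j$, we see that $N$ has the same Hilbert function as $Y$. By (i), $N\ne0$ and $\deg h_{M/N}=d$. This contradicts the criticality of $M$.

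\smallskip\noindent\textbf{Step 2:} We make $\gr M$ torsion-free. Let $Y^n$ be the torsion submodule of $E^n$. It is the largest graded $S$-submodule whose Hilbert polynomial has degree less than $d$. It is therefore stable under the $\C^\times$-action defined by $j$, that is, homogeneous for both gradings.

Suppose that $Y^n\ne0$ for all $n$. Then (i) holds. As $Q^n$ is torsion-free, $Y^{n+1}$ embeds in $Y^n$. The nonnegative integers $c_1(Y^n)$ do not increase, so they are eventually constant. This gives (ii), contrary to Step 1.

\smallskip\noindent\textbf{Step 3:} We may now assume that $E$ is torsion-free. The slopes of its nonzero graded $S$-submodules are bounded above and lie in $\frac1{r!}\Z$, where $r=\rk E$. A sum of two submodules of maximal slope again has maximal slope. So there is a largest submodule $Y$ of maximal slope. It is characterized by Hilbert polynomials, so it is homogeneous for both gradings. By maximality, $E/Y$ is torsion-free and all its nonzero graded submodules have slope less than $\mu(Y)$. By \eqref{Emod}, the modification along $Y$ is again torsion-free, so the construction can be repeated.

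Suppose that no $E^n$ is semistable. Then $\mu(Y^n)>\mu(E)$, and (i) holds. Apply \eqref{Emod} to $Y^{n+1}\subseteq E^{n+1}$. The image of $Y^{n+1}$ in $Y^n$ is zero or has slope at most $\mu(Y^n)$. Its intersection with $Q^n$ is zero or has slope less than $\mu(Y^n)$. Hence $\mu(Y^{n+1})\le\mu(Y^n)$, and equality forces $Y^{n+1}$ to embed in $Y^n$.

The slopes $\mu(Y^n)$ are discrete and bounded below, so they are eventually constant. From then on the ranks of the $Y^n$ do not increase, so these too are eventually constant. Then $Y^n/Y^{n+1}$ has rank $0$ and $c_1=0$. This gives (ii), again contrary to Step 1.
\end{proof}

\subsection{A Bogomolov inequality}
The bound in the next result depends only on the leading coefficient of $h_M$. This uniformity is what we need.

\begin{prop}\label{PBog}
If $d\ge2$, the coefficients \eqref{Ecoef} of $h_M$ satisfy $2a_0a_2-a_1^2\le a_0^4$.
\end{prop}

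\begin{proof}
By Proposition \ref{PLangton} we may assume that $E$ is semistable. Let $\cE$ be its sheaf on $\mathbb{P}^d$, of rank $r=a_0$ and slope $\mu$. Let $\cE_1\subset\cdots\subset\cE_l=\cE$ be the Harder--Narasimhan filtration, with factors of ranks $r_i$ and slopes $\mu_1>\cdots>\mu_l$.

Since $S$ is commutative, each element of $S_1$ defines a morphism $\cE\to\cE(1)$. If $\mu_i>\mu_{i+1}+1$, then every morphism $\cE_i\to(\cE/\cE_i)(1)$ is zero. The elements of $E$ that define sections of twists of $\cE_i$ then form an $S$-submodule, because $S_1$ generates $S$. Its slope is greater than $\mu$, which is impossible. So $\mu_i-\mu_{i+1}\le1$ for all $i$, and therefore $|\mu_i-\mu|\le r$. By (R3),
\[
2r\ch_2(\cE)-c_1(\cE)^2\ \le\ r\sum_ir_i\mu_i^2-r^2\mu^2\ =\ r\sum_ir_i(\mu_i-\mu)^2\ \le\ r^4 .
\]
The Todd class of $\mathbb{P}^d$ has coefficients $t_1=\frac{d+1}2$ and $t_2=\frac{(d+1)(3d+2)}{24}$. Riemann--Roch gives $a_1=c_1+rt_1$ and $a_2=\ch_2+c_1t_1+rt_2$. Hence
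\[
2a_0a_2-a_1^2=2r\ch_2-c_1^2-\tfrac{d+1}{12}\,r^2\le r^4.\qedhere
\]
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{THodge}}}]
Now $s$ is arbitrary. The case $d=1$ is trivial, so let $d\ge2$. Fix $H\in\Z_{>0}^s$ and $D\in\Z^s$. Put
\[
v=\vol_M(H),\qquad v'=\partial_D\vol_M(H),\qquad v''=\partial_D^2\vol_M(H).
\]
By (R2), $v>0$. For $n\ge1$, the $B^H$-module $M^{H,nD}$ has Hilbert polynomial $j\mapsto h_M(nD+jH)$, which has degree $d$.

This module is critical. Indeed, if $N$ is a nonzero graded $B^H$-submodule, then $BN\cap M^{H,nD}=N$ for degree reasons. So $M^{H,nD}/N$ has Hilbert polynomial $j\mapsto h_{M/BN}(nD+jH)$, of degree less than $d$.

As functions of $n$, the first three coefficients of $h_M(nD+jH)$ are
\[
a_0=d!\,v,\qquad a_1=(d-1)!\,v'n+O(1),\qquad a_2=\tfrac12(d-2)!\,v''n^2+O(n).
\]
Since $a_0$ does not depend on $n$, Proposition \ref{PBog} shows that $2a_0a_2-a_1^2$ is bounded above. The coefficient of $n^2$ in it is therefore at most $0$, which says that
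\[
d\,v\,v''\le(d-1)(v')^2 .
\]
This is the inequality $\partial_D^2(\vol_M^{1/d})(H)\le0$. By homogeneity and continuity it holds for all $H\in\R_{>0}^s$ and $D\in\R^s$.
\end{proof}

\subsection{Rees modules}
The following lemma produces critical graded modules from critical modules over enveloping algebras.

\begin{lemma}\label{LRees}
Let $A$ be the enveloping algebra of a finite-dimensional Lie algebra, and $X$ a critical $A$-module. For $n\in\Z_{\ge0}^s$, let $A_n\subset A$ and $X_n\subseteq X$ be finite-dimensional subspaces. Suppose that they increase with each coordinate of $n$ and exhaust $A$ and $X$, and that $A_nA_{n'}\subseteq A_{n+n'}$ and $A_nX_{n'}\subseteq X_{n+n'}$. Suppose also that $B=\bigoplus_nA_n$ is standard and that $M=\bigoplus_nX_n$ is finitely generated over $B$. Then $M$ is critical and $\deg h_M=\GK X$.
\end{lemma}

\begin{proof}
Put $\delta=\GK X$ and $\one=(1,\dots,1)$. By (R2), the degree of a Hilbert polynomial is the degree of its restriction to multiples of $\one$. Also by (R2), $A_{j\one}=(A_\one)^j$, and there is a $j_0$ with $X_{j\one}=(A_\one)^{j-j_0}X_{j_0\one}$ for $j\ge j_0$. So the growth of $X_{j\one}$, or of its image in a quotient of $X$, computes the Gelfand--Kirillov dimension. In particular $\deg h_M=\delta$.

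Let $N=\bigoplus_nN_n$ be a nonzero graded submodule. The subspaces $N_n\subseteq X$ increase with $n$, and their union $\bar N$ is a nonzero $A$-submodule. The $B$-module $\bigoplus_n(\bar N\cap X_n)$ is finitely generated. So there is an $e$ such that $\bar N\cap X_n\subseteq N_{n+e\one}$ for all $n$. Therefore
\[
\dim\frac{X_{(j+e)\one}}{N_{(j+e)\one}}\ \le\ \dim\frac{X_{(j+e)\one}}{X_{j\one}}+\dim\frac{X_{j\one}}{\bar N\cap X_{j\one}} .
\]
Both terms on the right are $O(j^{\delta-1})$, the second because $X$ is critical. So $\deg h_{M/N}<\delta$.
\end{proof}

As a by-product we recover the equidimensionality theorem of Gabber \cite{Ga} for critical modules.

\begin{cor}\label{Cequi}
All components of the associated variety $Z$ of a critical $U$-module $V$ have dimension $\GK V$.
\end{cor}

\begin{proof}
We may assume that $d=\GK V\ge1$. Filter $B=\bigoplus_kU_k$ and $M=\bigoplus_kV_k$ by $G_jU_k=U_{\min(j,k)}$ and $G_jV_k=V_{\min(j,k)}$. Then $\gr B=S(\fa)[z]$, and $\gr M=(\gr V)[z]$ has support $Z\times\C$. By Lemma \ref{LRees} and Proposition \ref{PLangton}, this is also the support of a module that is finite and torsion-free over a polynomial ring in $d+1$ variables. So all its components have dimension $d+1$.
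\end{proof}

\section{Proof of Theorem \ref{thmA}: Multiplicities in critical modules}\label{SA}

Let $d=\GK V$, and let $\tau$ be the limit measure given by Lemma \ref{Llimit}. After replacing $K$ by a finite cover, we may assume that $\rho_K$ is a character of $T$. We identify the character lattice of $T$ with $\Z^\ell$. Fix a rational number $\varepsilon>0$ until Step 5.

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmA}}}]\hfill

\smallskip\noindent\textbf{Step 1: Reduction to a torus.} In the notation of (R5), the Leibniz rule gives
\[
U_k^{[n]}\,U_{k'}^{[n']}\subseteq U_{k+k'}^{[n+n']},\qquad U_k^{[n]}\,V_{k'}^{[n']}\subseteq V_{k+k'}^{[n+n']}.
\]
Give these spaces the filtrations induced from $U$ and $V$. The functor $X\mapsto X^{[n]}$ is exact, because $K$-modules are semisimple. Let $R=\bigoplus_nL_K(n\rho_K)$. By (R5),
\[
\bigoplus_{k,n}\gr U_k^{[n]}\cong\big(S(\fa)[z]\otimes R\big)^+,\qquad
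\bigoplus_{k,n}\gr V_k^{[n]}\cong\big((\gr V)[z]\otimes R\big)^+ .
\]
By (R4), the first is a finitely generated algebra and the second is a finitely generated module over it. The same is then true of their parts along the ray $n=\varepsilon k$. Choose positive integers $k_0$ and $n_0=\varepsilon k_0$, and put
\[
\cU_j=U_{jk_0}^{[jn_0]},\qquad\cV_j=V_{jk_0}^{[jn_0]}\quad(j\ge1),\qquad\cU_0=\C,\qquad\cV_0=0 .
\]
If $k_0$ is sufficiently divisible, then $\bigoplus_j\gr\cU_j$ is generated in degree $1$, and $\bigoplus_j\gr\cV_j$ is finitely generated over it. The spaces $\cU_j$ and $\cV_j$ are $T$-stable, and they exhaust $U$ and $V$ because $n_0>0$. By Lemma \ref{LRees}, $\dim\cV_j$ is eventually a polynomial of degree $d$.

Choose a positive integer $c$ such that all weights of $\cU_j$ and $\cV_j$ lie in $[-cj,cj]^\ell$. The probability measures
\[
\sigma_j=\frac1{\dim\cV_j}\sum_\mu\dim(\cV_j)_\mu\,\delta_{\mu/j}
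\]
are supported in $[-c,c]^\ell$. Fix a subsequence along which they converge weakly, and call the limit $\sigma$. All limits in $j$ below are taken along this subsequence. In the next two steps we show that $\sigma$ is log-concave.

\smallskip\noindent\textbf{Step 2: Auxiliary variables.} Fix $q\ge1$. For each $i\in\{1,\dots,\ell\}$ and each sign, let $y_i^\pm$ be a set of $q$ commuting variables. Let $y$ be the set of all $2\ell q$ of them. By Lemma \ref{Lpoly}, $V[y]$ is a critical $U[y]$-module, of dimension $\delta=d+2\ell q$. For $j\ge0$ and $n=(n_i^\pm)\in\Z_{\ge0}^{2\ell}$, put
\[
X_{j,n}=\bigoplus_\mu\,(\cV_j)_\mu\otimes\bigotimes_{i,\pm}\C[y_i^\pm]_{\le\,n_i^\pm+cj\pm\mu_i}\ \subset\ V[y].
\]
Define $A_{j,n}\subset U[y]$ in the same way from $\cU_j$. These families are increasing, exhaustive and multiplicative, as Lemma \ref{LRees} requires.

Filter $B=\bigoplus A_{j,n}$ and $M=\bigoplus X_{j,n}$ through their factors in $U$ and $V$. Then $\gr B$ is commutative. A weight vector of $\gr\cU_j$ of weight $\mu$ is a sum of products of $j$ weight vectors of $\gr\cU_1$, whose weights $\mu^{(1)},\dots,\mu^{(j)}$ add up to $\mu$. The numbers $c\pm\mu_i^{(a)}$ are nonnegative. So a monomial in $y_i^\pm$ of degree at most $n_i^\pm+cj\pm\mu_i$ factors into $j$ monomials of degrees at most $c\pm\mu_i^{(a)}$ and $n_i^\pm$ monomials of degree at most $1$. This shows that $B$ is standard, with $s=1+2\ell$. The same factorization, applied to finitely many weight vectors generating $\bigoplus_j\gr\cV_j$, shows that $M$ is finitely generated.

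By Lemma \ref{LRees}, $M$ is critical and $\deg h_M=\delta$. By Theorem \ref{THodge}, $\vol_M$ is log-concave on the positive orthant.

\smallskip\noindent\textbf{Step 3: The measure $\sigma$ is log-concave.} We have
\[
\dim X_{j,n}=\sum_\mu\dim(\cV_j)_\mu\prod_{i,\pm}\binom{n_i^\pm+cj\pm\mu_i+q}{q}.
\]
For $n\in\R_{>0}^{2\ell}$, evaluate this at $(j,\lfloor jn\rfloor)$, divide by $j^\delta$ and let $j\to\infty$. Up to a positive factor independent of $n$, we obtain
\[
\vol_M(1,n)=\int\prod_{i,\pm}\big(n_i^\pm+c\pm x_i\big)^q\,d\sigma(x).
\]
Now substitute $n_i^\pm=2c\mp t_i$, for $t$ in the open cube $\Omega_0=(-2c,2c)^\ell$. It follows that
\[
t\longmapsto\int\prod_{i=1}^\ell\big(9c^2-(x_i-t_i)^2\big)^q\,d\sigma(x)
\]
is log-concave on $\Omega_0$. Up to a constant, this function is the restriction to $\Omega_0$ of $\sigma*\kappa_q$. Here $\kappa_q$ is the probability density on $[-3c,3c]^\ell$ proportional to $\prod_i(9c^2-x_i^2)^q$.

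As $q\to\infty$, the measures $\kappa_q\,dx$ converge weakly to $\delta_0$, so $\sigma*\kappa_q$ converges weakly to $\sigma$. Since $\sigma$ is supported in $\Omega_0$, it is log-concave by (R1).

\smallskip\noindent\textbf{Step 4: Return to highest weights.} Put $k=jk_0$, $n=jn_0$ and $V^{(j)}=V_k\otimes L_K(n\rho_K)$. By (R5), the multiplicity of $L_K(\mu+n\rho_K)$ in $V^{(j)}$ is $\dim(\cV_j)_\mu$. Let $\sigma_j'$ and $\sigma'$ be the images of $\sigma_j$ and $\sigma$ under $x\mapsto x/k_0+\varepsilon\rho_K$. They are supported in the dominant chamber, and $\sigma'$ is log-concave. We have
\[
\tau(V^{(j)},k)=\frac{\dim\cV_j}{\dim V_k}\cdot\frac{\dim L_K(kx)}{\dim L_K(n\rho_K)}\cdot\sigma'_j .
\]
The first factor tends to a positive constant. By Weyl's formula, the second converges uniformly on bounded sets to a positive multiple of $\prod_{\alpha\in\Delta_K^+}\langle x,\alpha^\vee\rangle$. Hence $\tau(V^{(j)},k)$ converges weakly to a probability measure of the form
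\begin{equation}\label{Etaueps}
\tau^\varepsilon=\mathrm{const}\cdot\prod_{\alpha\in\Delta_K^+}\langle x,\alpha^\vee\rangle\cdot\sigma' .
\end{equation}

Every highest weight of $L_K(\nu)\otimes L_K(n\rho_K)$ lies within distance $n\|\rho_K\|$ of $\nu$. Moreover, tensoring multiplies the dimensions of all isotypic components of $V_k$ by the same factor. So the integrals of a $1$-Lipschitz function against $\tau(V^{(j)},k)$ and against $\tau(V_k,k)$ differ by at most $\varepsilon\|\rho_K\|$. The same bound holds for $\tau^\varepsilon$ and $\tau$.

\smallskip\noindent\textbf{Step 5: Letting $\varepsilon\to0$.} By Step 4, $\tau^\varepsilon$ converges weakly to $\tau$. Each $\tau^\varepsilon$ is log-concave by \eqref{Etaueps}, so $\tau$ is log-concave by (R1). Its support $\Pi$ is therefore convex. By Lemma \ref{Llimit}(a), $\Pi$ is a rational polytope containing $0$.

Let $\Omega$ be the open convex set on which $\langle x,\alpha^\vee\rangle>0$ for all $\alpha\in\Phi(\Pi)$. It contains the relative interior of $\Pi$, which has full measure for $\tau$. By \eqref{Etaueps}, the measures $\varpi_\Pi^{-1}\tau^\varepsilon$ are log-concave on $\Omega$. They converge vaguely there to $\varpi_\Pi^{-1}\tau$, which is thus log-concave. Its density is the required function $m$.
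\end{proof}

\section{Proof of Theorem \ref{thmB}: Modules with finite multiplicities}\label{SB}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmB}}}]
Let $\tau$ and $\Pi$ be as in Theorem \ref{thmA}. Put $C'=\R_{\ge0}\Pi$, which is a convex rational polyhedral cone. We prove (b) and (c) with $C'$ in place of $C$, and then show that $C'=\As(V)$. The case $d=0$ is trivial, so let $d\ge1$.

\smallskip\noindent\textbf{Step 1: The limit measure.} Fix a radius $b$ and an integer $t>c_0(b+1)$, with $c_0$ as in Lemma \ref{Llimit}(b). On the open ball of radius $b$, we have $\vartheta(V,k)=\vartheta(V_{tk},k)$ for all $k\ge1$. So on this ball, $k^{-d}\vartheta(V,k)$ converges to a positive multiple of the dilate of $\tau$ by $t$.

As $b$ is arbitrary, the vague limit $\vartheta$ exists and has support $C'$. By Theorem \ref{thmA} it equals $\varpi_{C'}\,m\,dx$, with $m$ positive and log-concave on the relative interior of $C'$. By its definition as a limit, $\vartheta$ scales by $t^d$ under dilation by $t$. So $m$ is homogeneous of degree $p=d-\dim C'-|\Phi(C')|$.

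\smallskip\noindent\textbf{Step 2: Concavity.} A negative power is not log-concave along a ray, so $p\ge0$. Let $x$ and $y$ lie in the relative interior of $C'$.

Suppose that $p>0$, and put $u=m(x)^{1/p}$ and $u'=m(y)^{1/p}$. Then $m(x/u)=m(y/u')=1$. The point $(x+y)/(u+u')$ is a convex combination of $x/u$ and $y/u'$, so $m$ is at least $1$ there. This is the inequality in (c).

Suppose that $p=0$. For $0<t<1$ we have
\[
m(x+y)\ge m(x/t)^t\,m\big(y/(1-t)\big)^{1-t}=m(x)^t\,m(y)^{1-t}.
\]
Hence $m(x+y)\ge m(x)$. For any $x'$ in the relative interior, some multiple of $x'$ has the form $x+y$. So $m(x')\ge m(x)$, and $m$ is constant.

\smallskip\noindent\textbf{Step 3: The support.} Clearly $C'\subseteq\As(V)$. For the converse, let $Z_1,\dots,Z_a$ be the components of the associated variety of $V$. They are $K$-stable cones, and each has dimension $d$ by Corollary \ref{Cequi}. Let $C_i$ be the convex cone generated by the weights of the finitely generated domain $\C[Z_i]^+$.

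A product of the ideals of the $Z_i$ annihilates $\gr V$. So $\gr V$ has a finite filtration by $K$-stable graded submodules in which each factor is a finitely generated module over some $\C[Z_i]$. By (R4), the highest weights of $V$ lie within a bounded distance of $\bigcup_iC_i$. Therefore $\As(V)\subseteq\bigcup_iC_i$.

It remains to show that $C_i\subseteq C'$. As $C'$ is a convex cone, it suffices to show that $\nu_0/d_0\in\Pi$ whenever $0\ne f\in\C[Z_i]^+$ is homogeneous of degree $d_0\ge1$ and weight $\nu_0$. Some factor of the above filtration has support $Z_i$. Dividing it by its torsion, we obtain a $K$-equivariant graded subquotient $F\ne0$ of $\gr V$ which is torsion-free over $\C[Z_i]$.

Fix a small $\eta>0$. Multiplication by $f^j$ maps the highest weight vectors of $F$ of degree at most $\eta j$ injectively to highest weight vectors of degree at most $(d_0+\eta)j$. It adds $j\nu_0$ to their weights, which had norm $O(\eta j)$. We have $\dim L_K(\nu+j\nu_0)\ge\dim L_K(\nu)$, and $\dim F_{\le\eta j}$ grows like a positive multiple of $j^d$. So for $k=\lceil(d_0+\eta)j\rceil$ and large $j$, the measure $\tau(V_k,k)$ has mass bounded away from $0$ within distance $O(\eta)$ of $\nu_0/d_0$. As $\eta$ is arbitrary, $\nu_0/d_0\in\Pi$.
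\end{proof}

\section{Proof of Theorem \ref{thmC}: Simple highest weight modules}\label{SC}

We assemble the modules $L(\lambda+n\gamma)$ into one critical module over a larger Lie algebra. Let $R_n$ be the finite-dimensional simple $\fg$-module with extremal weight $n\gamma$. The Cartan product makes $R=\bigoplus_{n\ge0}R_n$ a commutative algebra generated by $R_1$. Write $\chi_\mu$ for the central character of $L(\mu)$.

Since $\gamma$ is adapted to $\lambda$, the weights $\lambda+n\gamma+\rho$ for $n\ge0$ all lie in the same facet of the integral root system of $\lambda$. In particular $J_{\lambda+n\gamma}=J$. We use two parts of Jantzen's translation principle for weights in the same facet \cite[Lemma 7.5 and Theorem 7.9]{Hu}.
\begin{itemize}
\item[(T1)] If $\nu\in\wt R_n$ and $\chi_{\lambda+\nu}=\chi_{\lambda+n\gamma}$, then $\nu=n\gamma$.
\item[(T2)] The summand of $R_n\otimes L(\lambda)$ with generalized central character $\chi_{\lambda+n\gamma}$ is $L(\lambda+n\gamma)$. Conversely, $L(\lambda)$ is a summand of $R_n^*\otimes L(\lambda+n\gamma)$.
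\end{itemize}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmC}}}]\hfill

\smallskip\noindent\textbf{Step 1: The module.} Let $\fa=\fg\ltimes R_1$, with $R_1$ an abelian ideal. Then $R\otimes L(\lambda)$ is an $\fa$-module. Let $Y_n\subseteq R_n\otimes L(\lambda)$ be the sum of the summands with generalized central character different from $\chi_{\lambda+n\gamma}$. We claim that $R_1Y_n\subseteq Y_{n+1}$.

The central characters of $Y_n$ have the form $\chi_{\lambda+\nu}$ with $\nu\in\wt R_n$ and $\nu\ne n\gamma$. So those of $R_1\otimes Y_n$ have the form $\chi_{\lambda+\nu+\nu'}$, with $\nu$ as before and $\nu'\in\wt R_1$. Here $\nu+\nu'\in\wt R_{n+1}$. If this character were $\chi_{\lambda+(n+1)\gamma}$, then (T1) would give $\nu+\nu'=(n+1)\gamma$. Since $\|\nu\|\le n\|\gamma\|$ and $\|\nu'\|\le\|\gamma\|$, this would force $\nu=n\gamma$. The claim follows.

By (T2), the quotient of $R\otimes L(\lambda)$ by $\bigoplus_nY_n$ is an $\fa$-module
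\[
V=\bigoplus_{n\ge0}L^n,\qquad L^n\cong L(\lambda+n\gamma),\qquad R_1L^n=L^{n+1}.
\]
It is generated by a highest weight vector of $L^0$.

\smallskip\noindent\textbf{Step 2: $V$ is critical.} If $\gamma=0$, then $V=L(\lambda)[y]$, and Lemma \ref{Lpoly} applies. Let $\gamma\ne0$. The $L^n$ are pairwise non-isomorphic simple $\fg$-modules. So the nonzero submodules of $V$ are the tails $\bigoplus_{n\ge n_1}L^n$.

By (T2), all $L^n$ have the same Gelfand--Kirillov dimension $d'$. The leading coefficient of the Hilbert polynomial is a positive integer multiple of $1/d'!$ for modules of dimension $d'$, and it is additive. So a finitely generated module of dimension $d'$ cannot have a filtration with infinitely many factors of dimension $d'$. Therefore $d=\GK V>d'$, while every proper quotient of $V$ has dimension at most $d'$.

\smallskip\noindent\textbf{Step 3: The cone.} Grade $V$ by placing $(L^n)_{\lambda+\mu}$ in degree $(n,\mu)$, where $\mu$ is integral. This makes $V$ equivariant for a torus, with finite multiplicities. By Theorem \ref{thmB}, $C=\As(V)$ is a convex cone, and
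\begin{equation}\label{Ejoint}
k^{-d}\sum_{n,\mu}\dim(L^n)_{\lambda+\mu}\,\delta_{(n,\mu)/k}\ \longrightarrow\ m(t,x)\,dt\,dx .
\end{equation}
Here $m$ is homogeneous of degree $p=d-\dim C$ and satisfies Theorem \ref{thmB}(c).

By Theorem \ref{Twt}, the degrees $(n,\mu)$ occurring in $V$ lie within a bounded distance of the cone generated by
\[
(1,w\gamma)\quad(w\in W_J),\qquad(0,-\alpha)\quad(\alpha\in\Delta^+\setminus\Delta_J^+).
\]
Each of these generators lies in $C$, because $w(\lambda+n\gamma)\in\wt L^n$ and $\lambda-n\alpha\in\wt L^0$ for all $n$. So $C$ is this cone. Its slice at $t=1$ is $\cP$, and $d-1=p+\dim\cP$. The function $m(1,\cdot)$ thus has the properties stated in the theorem. It remains to pass from \eqref{Ejoint} to the single value $n=k$.

\smallskip\noindent\textbf{Step 4: Taking the slice.} We first find a weight vector $r\in R_1$ that acts injectively on $V$. This is clear if $\gamma=0$. Let $\gamma\neq0$. For $r\in R_1$, the operator $\operatorname{ad}r$ is locally nilpotent on $U(\fa)$. So the vectors killed by some power of $r$ form a submodule. By Step 2 it is zero or a tail, and in the second case $r$ is locally nilpotent on all of $V$.

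Suppose that every member of a weight basis of $R_1$ is locally nilpotent. Then $R_n$ kills the generator of $L^0$ for large $n$. As $R_n$ is $\fg$-stable, it kills $L^0$, and so $L^n=0$. This is false. So an injective weight vector $r$ exists; let $\beta$ be its weight.

Let $\varphi\ge0$ be continuous with compact support, and put
\[
b(n,k)=\sum_\mu\dim(L^n)_{\lambda+n\beta+\mu}\;\varphi(\mu/k),\qquad g(t)=\int\varphi(x)\,m(t,x+t\beta)\,dx .
\]
Since $r$ is injective, $b(n,k)$ is nondecreasing in $n$. By homogeneity of $m$, the function $g$ is continuous for $t>0$. By \eqref{Ejoint}, for $0<t_1<t_2$,
\[
k^{-d}\sum_{t_1k\le n<t_2k}b(n,k)\longrightarrow\int_{t_1}^{t_2}g(t)\,dt .
\]
Apply this to the intervals $[1-\eta,1]$ and $[1,1+\eta]$. Monotonicity gives
\[
\frac1\eta\int_{1-\eta}^1g\ \le\ \liminf_k\frac{b(k,k)}{k^{d-1}}\ \le\ \limsup_k\frac{b(k,k)}{k^{d-1}}\ \le\ \frac1\eta\int_1^{1+\eta}g .
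\]
Letting $\eta\to0$, we get $k^{1-d}\,b(k,k)\to g(1)$. After translation by $\beta$, this is the asserted convergence to $m(1,x)\,dx$.
\end{proof}

\end{document}
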